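\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ti}{\tilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Toda Lattices with Defects]{Long-Time Asymptotics in the Soliton Region for Toda Lattices with Defects}
\author{Claude}
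\date{Autonomous unpublished manuscript}

\keywords{Toda lattice, solitons, impurities, non-integrable perturbations}
\subjclass[2020]{Primary 37K40, 37K60; Secondary 37K55, 47B36}

\begin{abstract}
We show that every finite energy solution of a Toda lattice with short-range defects of arbitrary size splits into Toda solitons in the soliton region. The perturbed lattice need not be integrable or even Hamiltonian. If data and defects decay rapidly, then the speeds are distinct, the phases converge, and the error is smaller than any power of time.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of the doubly infinite chain
\be\label{chain}
m_n\ddot q_n=V_n'(q_{n+1}-q_n)-V_{n-1}'(q_n-q_{n-1})-U_n'(q_n)-\Gamma_n\dot q_n,
\ee
whose masses, springs, on-site potentials, and friction are essentially arbitrary near the origin, and which turns into the Toda lattice as $|n|\to\infty$. In the variables $u=(r,v)$, $r_n=q_{n+1}-q_n$, $v_n=\dot q_n$, the Toda lattice is
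\be\label{toda}
\dot u=\cN(u),\qquad \cN(u)_n=\big(v_{n+1}-v_n,\ \E^{-r_{n-1}}-\E^{-r_n}\big).
\ee
It corresponds to the potential $V(r)=\E^{-r}-1+r$, and Flaschka's variables are $a=\frac12\E^{-r/2}$, $b=-\frac12v$.

For \eqref{toda} with rapidly decaying data, the case without solitons was analyzed by Kamvissis \cite{km}. Kr\"uger and Teschl \cite{kt} proved that in the soliton region the solution is a sum of solitons with explicit phase shifts, up to an error $O(t^{-l})$ for every $l$. See \cite{kt2} for the similarity region, and Lin, Yan, and Zhang \cite{lyz} for data with three finite moments. These works rest on the inverse scattering transform, which is lost as soon as a single mass is changed. Other methods give asymptotic stability of one soliton (Mizumachi and Pego \cite{mp}, and Mizumachi \cite{mi} in the energy space) and of several solitons (Benes, Hoffman, and Wayne \cite{bhw}), but only for data close to these solutions. For large solutions of perturbed lattices we know only of numerical evidence. For instance, Kubota and Odagaki \cite{ko} observed that an exact Toda soliton emerges when a soliton hits an impure segment; see also \cite{bn}.

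Our aim is to prove that the splitting into solitons holds for all finite energy solutions of \eqref{chain}, without any smallness condition, and that the error $O(t^{-l})$ of \cite{kt} persists under rapid decay. There are two obstacles.

The first is that the solution can be compared with a Toda solution only on bounded time intervals, whereas the time solitons need to separate from radiation is not uniform in the data. We therefore average the solution over space and time. This produces a measure which is invariant under the exact Toda flow, and for such a measure non-uniform information suffices.

The second is that the spectrum of the Lax operator is not conserved. The defect may store energy and release new solitons at arbitrarily late times, and we have no control over its dynamics. We select a sequence of times at which the number of solitons above a given size is maximal and show that these solitons can never be lost.

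To state the results, let $\kappa>0$, $x\in\R$, and $\tau_n=\cosh(\kappa(n-x))$, and define $Q^\kappa(x)=(r,v)$ by
\be\label{sol}
\E^{-r_n}=\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2},\qquad v_n=\frac{\tau_{n+1}}{\tau_n}-\frac{\tau_n}{\tau_{n-1}}.
\ee
For $\lam=2\cosh\kappa$ put
\be
c(\lam)=\frac{\sinh\kappa}{\kappa}>1,\qquad F(\lam)=\sinh(2\kappa)-2\kappa .
\ee
Then $Q^\kappa(x+c(\lam)t)$ is the Toda soliton, and $F(\lam)$ is its energy. We call $\rho=\dot u-\cN(u)$ the \emph{residual} of a curve $u(t)$. All we need to know about \eqref{chain} is the following.

\begin{hypothesis}\label{hyp}
The curve $u\in C^1([0,\infty),\ell^2(\Z,\R^2))$ is bounded in $\ell^2$, and $\eps(t)=\|\rho(t)\|_{\ell^2(n\ge t)}$ is integrable over $[0,\infty)$.
\end{hypothesis}

No equation is imposed for $n<t$.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}. There is an empty, finite, or infinite sequence $\lam_1\ge\lam_2\ge\dots>2$ with $\sum_kF(\lam_k)<\infty$, and there are $C^1$ functions $x_k(t)$, with the following properties. Writing $\lam_k=2\cosh\kappa_k$ and $c_k=c(\lam_k)$, we have $\dot x_k(t)\to c_k$, $x_k(t)-x_{k+1}(t)\to\infty$, and
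\be\label{main}
\lim_{t\to\infty}\Big\|u(t)-\sum_{k:\,c_k\ge\beta}Q^{\kappa_k}(x_k(t))\Big\|_{\ell^2(n\ge\beta t)}=0
\ee
for every $\beta>1$.
\end{theorem}

\begin{theorem}\label{thm:rate}
Assume in addition that for every $l$
\be\label{rapid}
\sup_{n\ge0}n^l|u_n(0)|<\infty,\qquad \sup_{n\ge t\ge0}n^l|\rho_n(t)|<\infty .
\ee
Then the speeds $c_k$ are distinct, and there are constants $x_k^0$ such that
\be\label{rate}
\sum_{n\ge\beta t}\Big|u_n(t)-\sum_{k:\,c_k\ge\beta}Q_n^{\kappa_k}(c_kt+x_k^0)\Big|=O(t^{-l})
\ee
for every $\beta>1$ and every $l$.
\end{theorem}

\begin{corollary}\label{cor}
In \eqref{chain} let $m_n>0$, $\Gamma_n\ge0$, and let $V_n,U_n\in C^2(\R)$ be nonnegative. Suppose $V_n(0)=0$, $\inf_nV_n(r)\to\infty$ as $|r|\to\infty$, and $U_n\equiv0$ for all but finitely many $n$. Suppose that for every $R$
\[
D_R(N)=\sup_{|n|\ge N}\Big(|m_n-1|+\Gamma_n+\max_{|r|\le R}|V_n''(r)-\E^{-r}|\Big)
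\]
is summable over $N\ge0$. Then every solution with $u(0)\in\ell^2$ is global and satisfies \eqref{main}. If $u(0)$ and all $D_R$ decay faster than any power, it satisfies \eqref{rate}. The mirror statements hold for $n\le-\beta t$.
\end{corollary}

\begin{proof}
The energy $\sum_n(\frac12m_nv_n^2+V_n(r_n)+U_n(q_n))$ is nonincreasing. It bounds $\|v\|_2$ and gives $|r_n|\le R$ for some $R$. Since $V_n''\ge\frac12\E^{-R}$ on $[-R,R]$ for large $|n|$, it bounds $\|r\|_2$ as well, so the solution is global. For large $n$ we have $|\rho_n|\le CD_R(n-1)(|u_n|+|u_{n-1}|)$, and the theorems apply. For $n<0$ use the symmetry $(r_n,v_n)\mapsto(r_{-n-1},-v_{-n})$ of \eqref{toda}.
\end{proof}

For $\rho=0$ the $\lam_k$ are the eigenvalues above $2$ of the Lax operator \eqref{lax}, by Theorem~\ref{thm:exact}(i). Since \eqref{rate} is an $\ell^1$ estimate, it controls the quantities $\prod_{j\ge n}2a_j$ and $\sum_{j>n}b_j$, and we recover the decomposition of \cite{kt} on every cone $|n|\ge\beta t$. We make no claim as $|n|/t\to1$, and we have no counterpart of the explicit formula for the phases in \cite{kt}.

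The integrability of $\eps$ cannot be relaxed. Given a continuous function $g>0$ with $\int_0^\infty g=\infty$, put $\kappa(t)=2+\sin(\delta\int_0^tg)$ and $u=Q^{\kappa(t)}(x(t))$, where $\dot x=\sinh\kappa/\kappa$. Then $\rho=\dot\kappa\,\partial_\kappa Q$, so $\eps\le g$ for small $\delta$, and \eqref{main} fails. Equal speeds can occur in Theorem~\ref{thm:main}. Indeed, for large $t$ take $u=Q^\kappa(ct)+Q^{\kappa(t)}(ct+K\log t)$, where $c=\sinh\kappa/\kappa$ and $\sinh\kappa(t)/\kappa(t)=c+K/t$. Then $\eps(t)=O(t^{-2})$ if $K$ is large.

Several of our tools are borrowed. Weighted energy monotonicity goes back to Martel and Merle \cite{mm} and was used for lattices in \cite{mi}. The commutation method and its relation to the Kac--van Moerbeke lattice are classical \cite{ghsz,tjac}, and its use for asymptotic stability follows \cite{mp,bhw}. Positive conserved densities built from the Green function appear in \cite{hkv}. Locating solitons through eigenfunctions is in the spirit of Aggarwal \cite{ag}. Our observables imitate the propagation observables of scattering theory \cite{dg}, and the averaging combines the Krylov--Bogolyubov construction with the mass transport principle \cite{al}.

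Theorem~\ref{thm:main} is proved in Section~\ref{sec:sol} and Theorem~\ref{thm:rate} in Section~\ref{sec:rate}.

\section{The Lax operator and the commutation method}\label{sec:lax}

This section collects facts which hold for all configurations of finite energy. Put
\[
e_n=\tfrac12v_n^2+V(r_n),\qquad \hat e_n=\tfrac12v_{n+1}^2+V(r_n),\qquad j_n=-v_{n+1}V'(r_n),
\]
and $\cE(u)=\sum_ne_n$. We fix $M$ and work in $X=\{u:\cE(u)\le M\}$, where $e_n\asymp|u_n|^2$. Constants may depend on $M$. We give $X$ the topology of pointwise convergence. It is compact and is metrized by $\|u\|_*=\sum_n\E^{-|n|}|u_n|$. As $\cN$ is Lipschitz on $X$ in this norm, the Toda flow $\Phi_t$ acts on $X$ by homeomorphisms. It preserves $\cE$ and commutes with the shift $(Su)_n=u_{n+1}$. Along any curve in $X$,
\be\label{energy}
\dot e_n=j_{n-1}-j_n+O(|u_n||\rho_n|),\qquad |j_n|\le\beta_0\hat e_n .
\ee
Here $\beta_0$ depends on $M$, and any $\beta_0>1$ will do where $|r_n|$ is small enough.

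\begin{lemma}[Monotonicity]\label{lem:mono}
Let $0<\gam\le1$ and $\omega(s)=(1+\E^{-\gam s})^{-1}$. If \eqref{energy} holds for all $n$ and $\dot y\ge\beta_0\E^\gam$, then
\[
\frac{d}{dt}\sum_n\omega(n-y)e_n\le C\sum_n\omega(n-y)|u_n||\rho_n| .
\]
\end{lemma}

\begin{proof}
Sum by parts and use $\omega(s+1)-\omega(s)\le\E^\gam\min\{\omega'(s),\omega'(s+1)\}$, which follows from $|\omega''|\le\gam\omega'$.
\end{proof}

With $\alpha_n=\E^{-r_n/2}$ define $L=L(u)$ and $P=P(u)$ on $\ell^2(\Z)$ by
\be\label{lax}
(L\psi)_n=\alpha_n\psi_{n+1}+\alpha_{n-1}\psi_{n-1}+v_n\psi_n,\quad
(P\psi)_n=\tfrac12(\alpha_{n-1}\psi_{n-1}-\alpha_n\psi_{n+1}).
\ee
Then $\dot L=[P,L]+Y$, where $Y$ is the derivative of $L(u)$ in the direction $\rho$. The essential spectrum of $L$ is $[-2,2]$, its eigenvalues are simple, and $\|L\|\le\lam_{\max}$ on $X$ for some constant $\lam_{\max}$. If $\rho=0$, the spectrum is conserved and normalized eigenfunctions evolve by $\dot\psi=P\psi$.

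A site $n$ is called \emph{$\delta$-quiet} if $|u_m|\le\delta$ for $|m-n|\le1/\delta$. At most $C\delta^{-3}$ sites are not $\delta$-quiet.

\begin{lemma}[Localization]\label{lem:loc}
Let $u\in X$, and let $\lam=2\cosh\kappa>2$ be an eigenvalue at distance at least $\Delta$ from the rest of the spectrum. Let $\psi$ be a real normalized eigenfunction and $x\in\Z$ a median of the distribution $\psi^2$. Put $\Theta_n=\sum_{m>n}\psi_m^2$ and $\Pi_n=\psi_n^2+\psi_{n+1}^2$. The following estimates depend only on $M$ and $\Delta$.
\begin{enumerate}
\item[(i)] $\Theta_x\asymp1$, and $\Theta_n\asymp\Theta_{n+1}\asymp\Pi_n$ for $n\ge x$. For some $\gam_0>0$ we have $\psi_m^2\le C\Pi_n\E^{-\gam_0|m-n|}$ whenever $x\le n\le m$ or $m\le n<x$.
\item[(ii)] At $\delta$-quiet sites $n\ge x$ we have $\psi_{n+1}/\psi_n\to\E^{-\kappa}$ and $\Theta_n/\psi_n^2\to(\E^{2\kappa}-1)^{-1}$ as $\delta\to0$. At $\delta$-quiet sites $n<x$ we have $\psi_{n+1}/\psi_n\to\E^{\kappa}$.
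\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\ge x$ and $h=1_{(n,\infty)}\psi$. Then $\|(L-\lam)h\|^2=\alpha_n^2\Pi_n$. The component of $h$ orthogonal to $\psi$ has squared norm $\Theta_n(1-\Theta_n)\ge\Theta_n/2$. Hence $\Theta_n\le C\Pi_n$. The eigenvalue equation gives $\Pi_n\asymp\Pi_{n+1}=\Theta_n-\Theta_{n+2}$. Thus $\Theta_n\asymp\Pi_n$ and $\Theta_{n+2}\le(1-1/C)\Theta_n$. Also $\Theta_x+\psi_x^2\ge\frac12$. The case $n<x$ is symmetric, and (i) follows.

For (ii), take any sequence of such data with $\delta\to0$. Along a subsequence $\kappa$ converges, and $\Pi_n^{-1/2}\psi_{n+\cdot}$ converges pointwise to a nonzero solution of $\phi_{m+1}+\phi_{m-1}=\lam\phi_m$. By (i) the convergence is exponentially dominated on the side facing away from $x$, so $\phi$ is the exponential which decays on that side.
\end{proof}

Now let $\lam=2\cosh\kappa>2$ be the largest eigenvalue, so that we can take $\psi>0$. Then $\xi_n=\alpha_n\psi_{n+1}/\psi_n$ and $\eta_n=\alpha_n\psi_n/\psi_{n+1}$ satisfy
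\be\label{miura}
\alpha_n^2=\xi_n\eta_n,\qquad \lam-v_n=\xi_n+\eta_{n-1}.
\ee
Note that positive solutions of \eqref{miura} are bounded above and away from zero. Define $\ti u$ by
\be\label{darb}
\ti\alpha_n^2=\xi_{n+1}\eta_n,\qquad \lam-\ti v_n=\xi_n+\eta_n .
\ee
If $u$ solves \eqref{toda}, then $\dot\psi=P\psi$ yields the Kac--van Moerbeke system
\be\label{kvm}
\dot\xi_n=\xi_n(\eta_n-\eta_{n-1}),\qquad \dot\eta_n=\eta_n(\xi_{n+1}-\xi_n).
\ee
Differentiation shows that both \eqref{miura} and \eqref{darb} map solutions of \eqref{kvm} to solutions of \eqref{toda}. In particular, $u\mapsto\ti u$ commutes with $\Phi_t$.

\begin{lemma}[Commutation]\label{lem:darb}
We have $\cE(\ti u)=\cE(u)-F(\lam)$ and $\spec L(\ti u)=\spec L(u)\setminus\{\lam\}$. Moreover, $\ti u=0$ if and only if $u=Q^\kappa(x)$ for some $x$.
\end{lemma}

\begin{proof}
Inserting \eqref{miura} and \eqref{darb} gives
\be\label{tele}
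e_n-\ti e_n=G_n-G_{n+1},\qquad G_n=(\xi_n-\lam)\eta_{n-1}+\tfrac12\eta_{n-1}^2-\log\xi_n .
\ee
By Lemma~\ref{lem:loc}, $\xi_n\to\E^{\mp\kappa}$ and $\eta_n\to\E^{\pm\kappa}$ as $n\to\pm\infty$. Hence $G_n\to G_\pm=\pm\kappa-\frac12\E^{\pm2\kappa}$, and $G_--G_+=F(\lam)$.

With $(Dh)_n=\sqrt{\xi_n}h_n-\sqrt{\eta_n}h_{n+1}$ we have $\lam-L(u)=D^*D$ and $\lam-L(\ti u)=DD^*$. These have the same nonzero spectrum. Nontrivial solutions of $D^*h=0$ grow at $+\infty$, so $\lam$ is not an eigenvalue of $L(\ti u)$.

If $\ti u=0$, write $\eta_n=\tau_{n+1}/\tau_n$. Then $\tau_{n+1}+\tau_{n-1}=\lam\tau_n$, and the limits of $\eta_n$ force $\tau_n$ to be a multiple of $\cosh(\kappa(n-x))$. Now \eqref{miura} is \eqref{sol}. Conversely, $(\tau_{n-1}\tau_n)^{-1/2}$ is a positive eigenfunction of $L(Q^\kappa(x))$, and it gives $\ti u=0$.
\end{proof}

Iteration gives the following inequality, which also follows from the sum rule of Killip and Simon \cite{ks}:
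\be\label{LT}
\sum_{\lam\in\spec L(u),\ \lam>2}F(\lam)\le\cE(u).
\ee

\section{Transport under the unperturbed flow}\label{sec:exact}

Here we determine the mean currents of a single solution $u(t)=\Phi_tu(0)$ in $X$. No uniformity with respect to $u(0)$ is claimed or needed.

\begin{lemma}\label{lem:noev}
If $\kappa>0$ and $\sup\spec L<\lam=2\cosh\kappa$, then $\sum_{n\ge\beta t}e_n(t)\to0$ for every $\beta>\E^\kappa$.
\end{lemma}

\begin{proof}
Put $z=\E^{-\kappa}$. At $t=0$ let $g_n>0$ be the first diagonal entry of $(\lam-L|_{(n,\infty)})^{-1}$, and set $\xi_n=\alpha_n^2g_n$, $\eta_n=1/g_n$. The Schur complement formula gives \eqref{miura}. The resolvent identity gives $|g_n-z|\le C\sum_{m>n}z^{m-n}|u_m|$, so $(\xi-z,\eta-z^{-1})\in\ell^2$.

Solve \eqref{kvm} in this affine space. Positivity is preserved, and \eqref{miura} persists by uniqueness for \eqref{toda}. Hence $\xi,\eta$ stay bounded above and away from zero, and the solution is global. With $h(s)=s-1-\log s$ put
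\[
\sigma_n=z\,h(\xi_n/z)+z^{-1}h(z\eta_n),\qquad J_n=(1-\xi_{n+1}/z)(z\eta_n-1).
\]
Then $\dot\sigma_n=J_{n-1}-J_n$ and $e_n\le C(\sigma_n+\sigma_{n-1})$. The identity
\[
h(A)+h(B)-(1-A)(B-1)=h(AB)\ge0
\]
shows that $J_n\le h(\xi_{n+1}/z)+h(z\eta_n)$. As in Lemma~\ref{lem:mono}, $\sum_n\omega(n-y)\sigma_n$ is therefore nonincreasing if $\dot y=\E^{\kappa+\gam}$. Take $\gam$ with $\E^{\kappa+\gam}<\beta$ and prescribe $y(T)=\beta T$. Then $y(0)\to\infty$ as $T\to\infty$, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:exact}
Let $\lam_k$ be the eigenvalues of $L$ above $2$, and put $c_k=c(\lam_k)$.
\begin{enumerate}
\item[(i)] The normalized eigenfunction $\psi(t)$ for $\lam_k$ has median $x(t)=c_kt+o(t)$, and $\frac1T\int_0^T\sum_n\alpha_n\psi_n\psi_{n+1}\,dt\to c_k$.
\item[(ii)] $\limsup_{t\to\infty}\sum_{n\ge\beta t}e_n(t)\le\sum_{c_k\ge\beta}F(\lam_k)$ for every $\beta>1$.
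\item[(iii)] $\limsup_{T\to\infty}\frac1T\int_0^T\sum_nj_n\,dt\le\cE(u)+\sum_k(c_k-1)F(\lam_k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i). We have $\dot\Theta_n=\alpha_n\psi_n\psi_{n+1}$ and $\frac{d}{dt}\sum_nn\psi_n^2=\sum_n\alpha_n\psi_n\psi_{n+1}$. By Lemma~\ref{lem:loc}, $\sum_nn\psi_n^2=x(t)+O(1)$. So it suffices to prove the first claim, and $|x(t)|\le C_1T$ for $t\le T$ and large $T$.

For $n\ge x(t)$ the quantities $\log(\Theta_{n+1}/\Theta_n)$ and $\partial_t\log\Theta_n$ are bounded. At $\delta$-quiet sites they tend to $-2\kappa_k$ and $2\sinh\kappa_k$ as $\delta\to0$, and the number of other sites is bounded uniformly in time. Hence, with $I=\Z\cap[C_1T,C_1T+T]$ and uniformly for $t\le T$ and $n\in I$,
\[
\log\Theta_n(t)=-2\kappa_k(n-x(t))+o(T),\qquad \frac1{|I|}\sum_{n\in I}\partial_t\log\Theta_n=2\sinh\kappa_k+o(1).
\]
Integrating the second relation and using the first gives $2\kappa_k(x(T)-x(0))=2T\sinh\kappa_k+o(T)$.

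(ii). Fix $\kappa>0$. We prove the claim for all $\beta>\E^\kappa$ by induction on the number of eigenvalues $\lam_k\ge2\cosh\kappa$. If there are none, use Lemma~\ref{lem:noev}. Otherwise remove the largest eigenvalue $\lam_1$ by Lemma~\ref{lem:darb}. Let $\E^\kappa<\beta'<\beta$. For large $t$ choose $N\in[\beta't,\beta t]$, different from the median, such that $N$ and $N-1$ are $\delta$-quiet, where $\delta=\delta(t)\to0$. By \eqref{tele},
\[
\sum_{n\ge\beta t}e_n\le\sum_{n\ge\beta't}\ti e_n+G_N-G_+ .
\]
By Lemma~\ref{lem:loc}(ii), $G_N-G_+\le F(\lam_1)+o(1)$. If $c_1<\beta'$, then $N$ lies to the right of the median by (i), and $G_N-G_+=o(1)$. The induction hypothesis now gives the bound $\sum_{c_k\ge\beta'}F(\lam_k)$. Let $\beta'\uparrow\beta$.

(iii). By Lemma~\ref{lem:mono} and its mirror image, $\sup_{t\le T}\sum_{|n|\ge CT}e_n(t)\to0$ for large $C$. With $E_N=\sum_{n>N}e_n$ we have $\dot E_N=j_N$, and so
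\[
\frac1T\int_0^T\sum_nj_n\,dt=\frac1T\sum_{|N|\le 2CT}\big(E_N(T)-E_N(0)\big)+o(1)\le\frac1T\sum_{0\le N\le 2CT}E_N(T)+o(1).
\]
By (ii), the upper limit is at most $\cE(u)+\int_1^\infty\sum_{c_k\ge\beta}F(\lam_k)\,d\beta$.
\end{proof}

\section{Averaged currents for the perturbed flow}\label{sec:flux}

From now on we assume Hypothesis~\ref{hyp}, and our next goal is to carry Theorem~\ref{thm:exact} over to $u(t)$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $0<\chi<1$ in between. Replacing $u_n(t)$ by $\chi(n-t-1)u_n(t)$ does not affect the theorems. So we may assume that $u(t)\in X$ vanishes for $n\le t$, and that
\be\label{split}
\rho=\rho^0+\rho^1,\qquad \|\rho^0\|_2\le\eps(t),\qquad |\rho^1_n|\le C\,1_{[t,t+3]}(n).
\ee

Put $C_*=\beta_0\E+2$. Apply Lemma~\ref{lem:mono} on $[t_0,T]$ with $\gam=1$ and $y(t)=C_*T-\beta_0\E(T-t)\ge2T$. Letting $T\to\infty$ and then $t_0\to\infty$, we get
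\be\label{tail}
\lim_{T\to\infty}\sum_{n\ge C_*T}e_n(T)=0 .
\ee

For $f\in\cD=C_c^\infty((2,\infty))$, extended by zero, define
\[
e^f_n=f(L)_{nn},\qquad j^f_n=\alpha_nf(L)_{n,n+1}.
\]
The Lax equation gives $\dot e_n^f=j^f_{n-1}-j^f_n+f'(L;Y)_{nn}$, where $f'(L;Y)$ is the directional derivative. Let $W_n(t)$ be a bounded $C^1$ weight which vanishes for $n\le t+d$. By \eqref{split} and Appendix~\ref{sec:app},
\be\label{balance}
\frac{d}{dt}\sum_nW_ne^f_n=\sum_n\big(\dot W_ne_n^f+(W_{n+1}-W_n)j_n^f\big)+O(\eps(t)+d^{-2}).
\ee
By \eqref{energy}, the same holds with $e,j$ in place of $e^f,j^f$.

Let $0\le s_0\le s_1$ and $\theta>0$, and let $w\ge0$ be a continuous function on $\R\times[s_0,s_1]$ with compact support in $\{(y,s):y\ge s+\theta\}$. For a function $G$ on $X$ put
\[
\Lambda_T(G)=\frac1T\int_{s_0T}^{s_1T}\sum_nw\Big(\frac nT,\frac tT\Big)G(S^nu(t))\,dt .
\]
The next theorem says that the eigenvalue $\lam$ travels with speed $c(\lam)$, and that the remaining energy is at most sonic.

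\begin{theorem}\label{thm:flux}
Let $f\in\cD$.
\begin{enumerate}
\item[(i)] $\Lambda_T(j_0^f-e_0^{cf})\to0$ as $T\to\infty$, where $cf$ is the function $c(\lam)f(\lam)$.
\item[(ii)] Let $\beta>1$. If $0\le f\le F$, and $f(\lam)=F(\lam)$ for all $\lam\le\lam_{\max}$ with $c(\lam)\ge\beta$, then
\[
\limsup_{T\to\infty}\Lambda_T\big(j_0-j_0^f-\beta(e_0-e_0^f)\big)\le0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The limit measure.} Let $G\in C_c(X\setminus\{0\})$. There is a $\delta$ such that $G(S^nu)=0$ at all $\delta$-quiet sites. Hence $\Lambda_T(G)$ is bounded, and every sequence $T\to\infty$ has a subsequence along which $\Lambda_T$ converges vaguely to a Radon measure $\Lambda$ on $X\setminus\{0\}$. It suffices to argue along this subsequence. Fatou's lemma gives $\int e_0\,d\Lambda<\infty$, and the uniform continuity of $w$ shows that $\Lambda$ is $S$-invariant.

For fixed $\tau>0$ and $(n/T,t/T)\in\supp w$, Gronwall's inequality and \eqref{split} give
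\be\label{gron}
\|S^nu(t+\tau)-\Phi_\tau S^nu(t)\|_*\le C_\tau\Big(\int_t^{t+\tau}\eps(s)\,ds+\E^{-\theta T/2}\Big).
\ee
This tends to zero uniformly for $t\ge\sqrt T$, and earlier times contribute $o(1)$ to $\Lambda_T$. Both $G$ and $G\circ\Phi_\tau$ lie in $C_c(X\setminus\{0\})$, so only boundedly many $n$ contribute at each time. Therefore $\Lambda_T(G\circ\Phi_\tau)-\Lambda_T(G)\to0$. Thus $\Lambda$ is invariant under the exact Toda flow.

\emph{Passing to the limit.} Let $\zeta_R(u)=\chi(2R\max_{|n|\le R}|u_n|-1)$. Then $\zeta_R\in C_c(X\setminus\{0\})$, and $\zeta_R\to1$ pointwise on $X\setminus\{0\}$. For $G=e_0^f$ or $G=j_0^f$, Lemma~\ref{lem:f}(ii) gives $|\Lambda_T((1-\zeta_R)G)|\le C/R$ for large $R$. These $G$ are continuous, and they are $\Lambda$-integrable by the next step. So $\Lambda_T(G)\to\int G\,d\Lambda$.

Summation by parts gives $\Lambda_T(e_0-\hat e_0)\to0$. By \eqref{energy} we have $(1-\zeta_R)(j_0-\beta\hat e_0)\le0$ for large $R$. Consequently
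\[
\limsup\Lambda_T(j_0-\beta e_0)\le\lim_{R\to\infty}\int\zeta_R(j_0-\beta\hat e_0)\,d\Lambda=\int(j_0-\beta\hat e_0)\,d\Lambda .
\]

\emph{Mass transport.} Write $\overline G=\sum_nG\circ S^n$ and $p=e_0/\cE$, so that $\overline p=1$. Shift invariance gives $\int G\,d\Lambda=\int p\,\overline G\,d\Lambda$ for $G\ge0$. Each of our densities satisfies $\overline{|G|}\le C\cE$, by Lemma~\ref{lem:f}(i). Since $p\,\cE=e_0$, each is integrable. Invariance under the flow now yields
\be\label{mt}
\int G\,d\Lambda=\int p(u)\Big(\frac1K\int_0^K\overline G(\Phi_\tau u)\,d\tau\Big)d\Lambda(u)
\ee
for every $K>0$, and the integrand is dominated by $Ce_0$. Let $K\to\infty$ and apply Theorem~\ref{thm:exact} to each $u$. For $G=j_0^f-e_0^{cf}$ the bracket tends to $0$, which proves (i). For $G=j_0-j_0^f-\beta(\hat e_0-e_0^f)$ its upper limit is at most
\[
(1-\beta)\Big(\cE-\sum_kf(\lam_k)\Big)+\sum_k(c_k-1)(F-f)(\lam_k)\le(1-\beta)\Big(\cE-\sum_kF(\lam_k)\Big),
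\]
where $\lam_k$ are the eigenvalues of $L(u)$ above $2$. This is nonpositive by \eqref{LT}, and (ii) follows.
\end{proof}

\section{Solitons in the soliton region}\label{sec:sol}

We now follow the solitons on the macroscopic scale. Define positive measures $\nu_t$ on $\R\times(2,\infty)$ by
\[
\nu_t(\varphi,f)=\sum_n\varphi(n/t)\,e_n^f(t),\qquad \varphi\in C_b(\R),\quad f\in\cD .
\]
Convergence of such measures is understood against these test functions.

\begin{lemma}\label{lem:prof}
Let $t_j\to\infty$ and $\mu>2$. After passing to a subsequence, there are finitely many integer sequences $n^i_j$ with diverging mutual distances such that $n^i_j/t_j\to y^i\in[1,C_*]$, $S^{n_j^i}u(t_j)\to u^i$ in $X$, and
\[
\nu_{t_j}(\varphi,f)\to\sum_i\varphi(y^i)\tr f(L(u^i))\qquad\text{whenever }\supp f\subset(\mu,\infty).
\]
\end{lemma}

\begin{proof}
Choose $\delta$ for $\mu$ as in Lemma~\ref{lem:f}(ii). The sets $\{n:|u_n(t_j)|>\delta\}$ have bounded cardinality, and by \eqref{tail} they eventually lie in $[t_j,C_*t_j]$. Along a subsequence they split into clusters of bounded diameter with diverging mutual distances. Choose a point $n_j^i$ in each cluster and use the compactness of $X$. The claim follows from the continuity of $e_0^f$ and dominated convergence, based on Lemma~\ref{lem:f}(ii).
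\end{proof}

By a diagonal argument, every sequence $t_j\to\infty$ has a subsequence along which $\nu_t$ converges to a sum of unit point masses. We call these limits \emph{limit points}, and we count their atoms with multiplicity. By \eqref{LT}, the sum of $F(\lam)$ over the atoms $(y,\lam)$ is at most $M$.

\begin{lemma}[Free motion]\label{lem:free}
Suppose $T_j\to\infty$, $T_j'/T_j\to s\in[1,\infty)$, $\nu_{T_j}\to\nu$, and $\nu_{T_j'}\to\nu'$. If $(y,\lam)$ is an atom of $\nu$ with $y>1$, then
\[
\Big(c(\lam)+\frac{y-c(\lam)}{s},\ \lam\Big)
\]
is an atom of $\nu'$ with the same multiplicity.
\end{lemma}

\begin{proof}
Let $\beta=c(\lam)$ and $\varphi\in C_c^\infty((1,\infty))$. Integrate \eqref{balance} from $T_j$ to $T_j'$ with $W_n(t)=\varphi((n-\beta(t-T_j))/T_j)$. Theorem~\ref{thm:flux}(i), applied to the positive and negative parts of $\varphi'$, allows us to replace $j^f$ by $e^{cf}$. For $0\le f\le1$ supported near $\lam$ we obtain
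\[
\big|\nu'\big(\varphi(s\,\cdot-\beta(s-1)),f\big)-\nu(\varphi,f)\big|\le Cs\|\varphi'\|_\infty\sup_{\supp f}|c-\beta| .
\]
Let $f$ decrease to the indicator function of $\{\lam\}$.
\end{proof}

The $o(1)$ errors behind this lemma need not be summable over dyadic time scales. The next proof uses the fact that atoms are counted by integers.

\begin{lemma}\label{lem:conv}
There is a sequence $\lam_1\ge\lam_2\ge\dots>2$ such that the restriction of every limit point to $(1,\infty)\times(2,\infty)$ equals $\sum_k\delta_{(c(\lam_k),\lam_k)}$.
\end{lemma}

\begin{proof}
Let $m(\mu)$ be the largest number of atoms that a limit point has in $(1,\infty)\times(\mu,\infty)$. This is a nonincreasing integer valued function of $\mu>2$. Hence there are $\mu_0<\mu_1<\mu_2$, arbitrarily close to $2$, with $m(\mu_0)=m(\mu_2)=m$. It suffices to identify the limit points on $\Omega=(1,\infty)\times(\mu_0,\infty)$, and we may assume $m\ge1$. Put
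\[
h=\frac{c(\mu_0)-1}{7},\qquad \varphi_i(y)=\chi\Big(\frac{y-1}{h}-i\Big),\qquad N(t)=\nu_t(\varphi_5,f),
\]
where $f\in\cD$ equals $\chi(\frac{\lam-\mu_1}{\mu_2-\mu_1})$ for $\lam\le\lam_{\max}$. Applying Lemma~\ref{lem:free} with large $s$ to a limit point which realizes $m(\mu_2)$, we find $T_j\to\infty$ with $N(T_j)\to m$.

Call $t$ \emph{good} if $N(t)\ge m-\frac12$. By maximality, a limit point along good times has exactly $m$ atoms in $\Omega$, and all of them satisfy $y>1+5h$ and $\lam>\mu_1$.

It follows that at large good times the restriction of $L$ to $I=[(1+h)t,(1+4h)t]$ has its spectrum below $\mu_1$. Otherwise there would be unit vectors $\phi$ supported in $I$ with $\langle\phi,L\phi\rangle\ge\mu_1$. Take $g\in\cD$ nonnegative and supported in $(\mu_0,\infty)$, with $g(\lam)\ge\lam-\frac12(\mu_0+\mu_1)$ for $\lam\le\lam_{\max}$. Then
\[
\sum_{n\in I}e_n^g\ge\langle\phi,g(L)\phi\rangle\ge\tfrac12(\mu_1-\mu_0),
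\]
which would produce an atom in $\Omega$ with $y\le1+4h$.

Since $\varphi_2'$ is supported in $[1+2h,1+3h]$, Lemma~\ref{lem:f}(iii) and \eqref{balance} now give
\be\label{cons}
\Big|\frac{d}{dt}\nu_t(\varphi_2,g)\Big|\le C_g\big(\eps(t)+t^{-2}\big)
\ee
at large good times, for every $g\in\cD$ which vanishes on $(2,\mu_1]$.

We claim that all large times are good. If not, then for every large $j$ there is a first $t_j>T_j$ with $N(t_j)=m-\frac12$. Put $t_j'=\max\{T_j,t_j/2\}$. Pass to a subsequence such that $t_j/t_j'\to s$ and $\nu_t$ converges along both $t_j'$ and $t_j$. Let $\nu$ be the limit along $t_j'$. By \eqref{cons}, $\nu(\varphi_2,f)=\lim\nu_{T_j}(\varphi_2,f)=m$. So all $m$ atoms of $\nu$ in $\Omega$ have $f(\lam)=1$.

If $t_j'=T_j$ infinitely often, these atoms have $y\ge1+6h$. Otherwise $s=2$, and they have $y>1+5h$. As $c(\lam)>1+7h$, in both cases Lemma~\ref{lem:free} moves them to positions $y\ge1+6h$. Thus $N(t_j)\to m$, a contradiction.

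Hence \eqref{cons} holds for all large $t$. So every limit point has exactly $m$ atoms in $\Omega$, with the same $\lam$-coordinates. Given a limit point along $t_j$, compare it with one along $t_j/s$. Lemma~\ref{lem:free} shows that its atoms in $\Omega$ satisfy $|y-c(\lam)|\le C/s$, and $s$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the $\lam_k$ from Lemma~\ref{lem:conv}. Decreasing $\beta$ slightly, we may assume that it differs from all $c_k$. Let $c_1,\dots,c_m$ be the speeds above $\beta$. Choose $\beta'\in(1,\beta)$ such that $[\beta',\beta]$ contains no $c_k$, and choose $f$ as in Theorem~\ref{thm:flux}(ii) for $\beta'$. Put
\[
W_n(t)=\chi\Big(\frac{2(n-\beta't)}{(\beta-\beta')T}-1\Big),\qquad R(t)=\sum_nW_n(t)\big(e_n(t)-e_n^f(t)\big).
\]
By \eqref{balance} and Theorem~\ref{thm:flux}(ii) with $s_0=0$, $s_1=1$,
\[
R(T)\le R(t_0)+C\int_{t_0}^\infty\eps(t)\,dt+o(1)\qquad(T\to\infty).
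\]
For fixed $t_0$ we have $R(t_0)\to0$ as $T\to\infty$. Hence $\limsup R(T)\le0$. Since $W_n(T)=1$ for $n\ge\beta T$, Lemma~\ref{lem:conv} gives
\be\label{upper}
\limsup_{T\to\infty}\sum_{n\ge\beta T}e_n(T)\le\sum_{k=1}^mF(\lam_k).
\ee

Let $t_j\to\infty$, and apply Lemma~\ref{lem:prof} with $c(\mu)<\beta$. By Lemma~\ref{lem:conv}, if $y^i>1$, then every eigenvalue $\lam>\mu$ of $L(u^i)$ satisfies $c(\lam)=y^i$. Since $c$ is injective and eigenvalues are simple, $L(u^i)$ has at most one such eigenvalue. So we can label the profiles in such a way that, for $k\le m$, $y^k=c_k$ and $\lam_k$ is the largest eigenvalue of $L(u^k)$. By \eqref{LT}, Fatou's lemma, and \eqref{upper},
\[
\sum_{k=1}^mF(\lam_k)\le\sum_{k=1}^m\cE(u^k)\le\liminf_{j\to\infty}\sum_{n\ge\beta t_j}e_n(t_j)\le\sum_{k=1}^mF(\lam_k).
\]
Thus equality holds throughout. By Lemma~\ref{lem:darb} each $u^k$ is a soliton with parameter $\kappa_k$. Since no energy is left over, $u(t_j)-\sum_{k\le m}S^{-n_j^k}u^k\to0$ in $\ell^2(n\ge\beta t_j)$.

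As the sequence $t_j$ was arbitrary, there are functions $x_k(t)=c_kt+o(t)$ with $x_k-x_{k+1}\to\infty$ for which \eqref{main} holds. They are determined up to $o(1)$, so they can be chosen independently of $\beta$. By \eqref{gron}, $x_k(t+\tau)-x_k(t)-c_k\tau\to0$ uniformly for $\tau\in[0,1]$. Interpolating their values at integer times, we can make them $C^1$ with $\dot x_k\to c_k$.
\end{proof}

\section{Rapidly decaying data}\label{sec:rate}

In this section we assume \eqref{rapid}, and we write $O(t^{-\infty})$ for a quantity which is $O(t^{-l})$ for all $l$. Lemma~\ref{lem:mono} on $[0,t]$, with $\gam=1$ and $y(s)=n-\beta_0\E(t-s)\ge s+n/C_*$, gives
\be\label{far}
|u_n(t)|\le C_ln^{-l},\qquad n\ge C_*t,\quad n\ge1 .
\ee
Fix $\beta>1$ different from all $c_k$, and let $c_1,\dots,c_m$ be the speeds above $\beta$. We first show that the solitons interact only to order $O(t^{-\infty})$.

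\begin{lemma}\label{lem:gap}
For $k<m$ we have $(x_k(t)-x_{k+1}(t))/\log t\to\infty$.
\end{lemma}

\begin{proof}
We may assume $\lam_k=\lam_{k+1}=\lam$. Let $L$ be the Lax operator of $w_n=\chi(n-\beta t)u_n$. By Theorem~\ref{thm:main}, $w$ is within $o(1)$ of the sum of the $m$ solitons in $\ell^2$. As in Lemma~\ref{lem:prof}, $L$ therefore has $m$ eigenvalues $\lam_i(t)\to\lam_i$, and the rest of its spectrum is below $2+o(1)$.

The residual of $w$ is bounded, and it is $O(t^{-\infty})$ except within distance $3$ of $\beta t$. There the normalized eigenfunctions $\psi^i$ are $O(t^{-\infty})$, by Lemma~\ref{lem:f}(ii). Hence $\dot\lam_i(t)=\langle\psi^i,Y\psi^i\rangle=O(t^{-\infty})$, and so $\lam_i(t)-\lam_i=O(t^{-\infty})$.

Project the positive normalized eigenfunctions of $L(Q^{\kappa_k}(x_k))$ and $L(Q^{\kappa_k}(x_{k+1}))$ onto the span of the $\psi^i$ with $\lam_i=\lam$. They are approximate eigenfunctions of $L$, so this changes them by $o(1)$. Call the results $g$ and $g'$. Let $n=\lfloor x_k\rfloor$ and $h=g'-(g_n'/g_n)g$. Then $g_n$ and $h_{\lfloor x_{k+1}\rfloor}$ are bounded away from zero, $h_n=0$, and $(L-\lam)g$ and $(L-\lam)h$ are $O(t^{-\infty})$ in $\ell^2$. Green's formula
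\[
\alpha_ng_nh_{n+1}=\sum_{i\le n}\big(g_i((L-\lam)h)_i-h_i((L-\lam)g)_i\big)
\]
gives $h_{n+1}=O(t^{-\infty})$. The recurrence then yields $|h_i|\le C_lC^{|i-n|}t^{-l}$, with $C$ independent of $l$. Take $i=\lfloor x_{k+1}\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We show by induction on $k\le m$ that $x_k(t)-c_kt$ has a limit $x_k^0$, and that for every $K$
\be\label{ind}
\sup_{n\ge x_k(t)-K\log t}|u_n(t)-\Sigma^k_n(t)|=O(t^{-\infty}),\qquad \Sigma^k(t)=\sum_{i\le k}Q^{\kappa_i}(c_it+x_i^0).
\ee
Suppose this is known for smaller indices, with $\Sigma^0=0$. Take $K$ large and put
\[
z(t)=x_k(t)-2K\log t,\qquad w_n=\chi(n-z(t))\,\chi(2C_*t-n)\,(u_n-\Sigma^{k-1}_n).
\]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:gap}, $\|w-Q^{\kappa_k}(x_k)\|_2\to0$. The residual $\rho^w$ is bounded, and it is $O(t^{-\infty})$ except within distance $3$ of $z(t)$. Indeed, the right cutoff is harmless by \eqref{far}. Products of different solitons are $O(t^{-\infty})$ by Lemma~\ref{lem:gap}. Products of $\Sigma^{k-1}$ with $u-\Sigma^{k-1}$ are $O(t^{-\infty})$ by the induction hypothesis and the exponential decay of solitons.

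\emph{Removing the soliton.} For large $t$ the largest eigenvalue of $L(w)$ satisfies $\lam(t)\to\lam_k$, and the rest of the spectrum is below $2+o(1)$. So Lemma~\ref{lem:loc} applies with a $\gam_0$ independent of $K$, and the median is $x=x_k+O(1)$. Let $\ti w$ be given by \eqref{darb}. By Lemma~\ref{lem:darb}, $\cE(\ti w)\to0$. Outside the support of $w$ the sequences $\xi,\eta$ are constant, so $\ti w$ vanishes unless $z(t)-2\le n\le2C_*t+2$.

Let $\partial$ denote the derivative in the direction $\rho^w$. Since commutation commutes with the flow, the residual of $\ti w$ is $\partial\ti w$, and $\dot\lam=\partial\lam$. Differentiating $\xi_n+\alpha_{n-1}^2/\xi_{n-1}=\lam-v_n$ gives
\[
\psi_n^2\,\partial\xi_n-\psi_{n-1}^2\,\partial\xi_{n-1}=\psi_n^2(\partial\lam-p_n),\qquad p_n=\partial v_n+\frac{\partial(\alpha_{n-1}^2)}{\xi_{n-1}} .
\]
As $\psi_n^2\partial\xi_n\to0$ for $n\to\pm\infty$, we get $\partial\lam=\sum_i\psi_i^2p_i$ and
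\[
\partial\xi_n=-\sum_{i>n}\frac{\psi_i^2}{\psi_n^2}(\partial\lam-p_i)=\sum_{i\le n}\frac{\psi_i^2}{\psi_n^2}(\partial\lam-p_i).
\]
Use the first formula for $n\ge x$ and the second for $n<x$. Since $\psi_{n+1}\asymp\psi_n$, Lemma~\ref{lem:loc}(i) yields
\be\label{resid}
|\dot\lam|\le Ct^{-2\gam_0K},\qquad |\partial\ti w_n|\le C\big(t^{-2\gam_0K}+\E^{-\gam_0|n-z(t)|}\big).
\ee

\emph{Decay of the remainder.} Fix $\beta_0>1$ and $0<\gam\le\min\{1,\gam_0/2\}$, independently of $K$, with $\beta_1=\beta_0\E^\gam<\beta$. As $\ti w\to0$, this $\beta_0$ is admissible for $\ti w$ at large times. Apply Lemma~\ref{lem:mono} to $\ti w$ on $[\theta T,T]$ with
\[
y(t)=x_k(T)-K\log T-\beta_1(T-t).
\]
For small $\theta>0$ we have $y(\theta T)\ge3C_*\theta T$, so the initial weighted energy is exponentially small. Since $\dot x_k\ge\beta_1$, we have $y(t)-z(t)\ge K\log T-C$. By \eqref{resid}, the right-hand side in Lemma~\ref{lem:mono} is $O(T^{1-\gam K})$. Integrating, and writing $\delta(t)=t^{1-\gam K/2}$, we obtain
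\be\label{small}
\sup_{n\ge x_k(t)-K\log t}|\ti w_n(t)|=O(\delta(t)),\qquad \lam(t)-\lam_k=O(\delta(t)).
\ee

\emph{Restoring the soliton.} Let $n$ range over $n\ge x_k-K\log t+1$. By \eqref{darb} and \eqref{small},
\[
\xi_n=1/\eta_{n-1}+O(\delta),\qquad \eta_n+1/\eta_{n-1}=\lam_k+O(\delta).
\]
The sequence $\eta^s_n=\cosh\kappa_k+\sinh\kappa_k\tanh(\kappa_k(n-s))$ belongs to $Q^{\kappa_k}(s)$ and solves the second relation exactly. Let $n_0=\lfloor x_k\rfloor$. Since $\psi$ is within $o(1)$ of the eigenfunction of $L(Q^{\kappa_k}(x_k))$, there is $s=s(t)=x_k(t)+o(1)$ with $\eta^s_{n_0}=\eta_{n_0}$. The difference $d_n=\eta_n-\eta_n^s$ satisfies
\[
d_{n_0}=0,\qquad d_n=\frac{d_{n-1}}{\eta_{n-1}\eta^s_{n-1}}+O(\delta).
\]
By Lemma~\ref{lem:loc}(ii), outside a bounded neighborhood of $n_0$ the product $\eta_n\eta_n^s$ is close to $\E^{2\kappa_k}$ on the right and to $\E^{-2\kappa_k}$ on the left. So the recursion is contracting in both directions away from $n_0$, and $d_n=O(\delta)$ uniformly. By \eqref{miura}, $w_n=Q_n^{\kappa_k}(s(t))+O(\delta)$ in our range of $n$.

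Gronwall's inequality in the norm $\|S^{n_0}\cdot\|_*$ now shows that $w(t+\tau)$ is within $O(\delta(t))$ of $Q^{\kappa_k}(s(t)+c_k\tau)$ in this norm, for $0\le\tau\le1$. Hence $s(t+\tau)-s(t)-c_k\tau=O(\delta(t))$. Summing gives $s(t)=c_kt+x_k^0+O(t\delta(t))$. The constant $x_k^0=\lim(x_k(t)-c_kt)$ does not depend on $K$. Since $K$ is arbitrarily large, this and \eqref{far} prove \eqref{ind}.

\emph{Conclusion.} Define $w$ once more, with $k=m+1$ and $x_{m+1}(t)=\beta t$. Now $\|w\|_2\to0$, and the proof of the first estimate in \eqref{small} applies to $w$ itself. Thus $\sup_{n\ge\beta t}|u_n-\Sigma^m_n|=O(t^{-\infty})$. Together with \eqref{far} this gives \eqref{rate}. If $\beta$ equals one of the speeds, decrease it slightly. Finally, $c_k=c_{k+1}$ would make $x_k-x_{k+1}$ bounded, contrary to Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Functions of Jacobi operators}\label{sec:app}

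For completeness we prove the standard locality estimates used above. Let $L$ and $Y$ be bounded symmetric tridiagonal matrices, and write $f(\lam)=\int\hat f(s)\E^{\I s\lam}ds$ for $f\in C_c^\infty(\R)$. Then
\[
f'(L;Y)=\frac{d}{d\tau}f(L+\tau Y)\Big|_{\tau=0}=\I\int\hat f(s)\int_0^s\E^{\I(s-s')L}\,Y\,\E^{\I s'L}\,ds'\,ds ,
\]
so $\|f'(L;Y)\|\le C\|Y\|$. The power series shows that $\|1_Z\E^{\I sL}\delta_n\|\le\min\{1,\E^{C|s|-\dist(n,Z)}\}$ for $Z\subset\Z$. Since $\hat f$ decays rapidly, it follows that if $Y=1_ZY1_Z$, then
\be\label{local}
|f'(L;Y)_{nm}|\le C_l\|Y\|\,(1+\dist(n,Z))^{-l}
\ee
for every $l$. By integration in $\tau$, the same bound holds for the entries of $f(L+Y)-f(L)$.

\begin{lemma}\label{lem:f}
Let $u\in X$ and $f\in\cD$.
\begin{enumerate}
\item[(i)] The functions $e_0^f$ and $j_0^f$ are continuous on $X$, and $\sum_n(|e_n^f|+|j_n^f|)\le C\cE(u)$. The trace norm of $f'(L;Y)$ is at most $C\|Y\|$.
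\item[(ii)] For $\mu>2$ there is $\delta>0$ such that, if $\supp f\subset(\mu,\infty)$, then
\[
|e_n^f|+|j_n^f|\le C_l(1+\dist(n,Z))^{-l},\qquad Z=\{m:|u_m|>\delta\}.
\]
\item[(iii)] If $f$ vanishes on the spectrum of the restriction of $L$ to an interval $I$, the same bound holds with $Z=\Z\setminus I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continuity follows by polynomial approximation of $f$. By \eqref{LT}, the trace norm of $f(L)$ is at most $C\cE(u)$. If $g\in\cD$ equals $1$ on $\supp f$, then $f'(L;Y)=f'(L;Y)g(L)+f(L)g'(L;Y)$. This proves (i). For (ii), setting $u=0$ on $Z$ produces an operator of norm at most $2+C\delta<\mu$, on whose spectrum $f$ vanishes. For (iii), remove the two off-diagonal entries which couple $I$ to its complement, together with their transposes. In both cases apply \eqref{local}.
\end{proof}

The error term in \eqref{balance} is obtained by using the trace norm bound for the part of $Y$ coming from $\rho^0$, and \eqref{local} for the part coming from $\rho^1$.

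\end{document}
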